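\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\He}{\dot H^{1}_{e}}
\newcommand{\Ql}{Q_{\frac{1}{\lambda(t)}}}
\title[Infinite time blow-up for wave maps]{A short construction of infinite time blow-up solutions to the energy critical wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35L05, 35L71}
\begin{document}

\begin{abstract}
We study 1-equivariant wave maps of degree one from $\R^{2+1}$ to $\mathbb{S}^{2}$. For $b>0$ and $\lambda$ in a symbol class modelled on $\log^{-b}(t)$, Pillai constructed a solution which is the sum of a soliton with length scale asymptotic to $\lambda(t)$, a smooth free wave of finite energy, and an error of energy $O(t^{-2}\log^{-2b}(t))$. We give a short, self-contained proof of this theorem, in which the length scale is exactly $\lambda(t)$. We prescribe the slope $\partial_{r}u(t,0)=2/\lambda(t)$ of the polar angle on the time axis and solve the equation outward in $r$. This problem is a contraction with constant $5/8$, with no smallness assumption. The same proof gives the length scale $t^{a}$ for every $a<1$.
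\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $(r,\theta)$ be polar coordinates on $\R^{2}$. The 1-equivariant map
$$\Phi_{u}=(\cos\theta\sin u,\ \sin\theta\sin u,\ \cos u):\R^{2+1}\to\mathbb{S}^{2},\qquad u=u(t,r),$$
is a wave map when
\begin{equation}\label{wm}
-\partial_{tt}u+\partial_{rr}u+\frac1r\partial_{r}u=\frac{\sin(2u)}{2r^{2}}.
\end{equation}
As in \cite{p1}, a \emph{finite energy solution} is a distributional solution for which $\Phi_{u}\in C^{0}_{t}\dot H^{1}(\R^{2})$ and $\partial_{t}\Phi_{u}\in C^{0}_{t}L^{2}(\R^{2})$. The solitons $Q_{\lambda}(r)=2\arctan(\lambda r)$ are static solutions of degree one. Radiation is described by the free equation
\begin{equation}\label{free}
\Box_{1}v:=-\partial_{tt}v+\partial_{rr}v+\frac1r\partial_{r}v-\frac{v}{r^{2}}=0.
\end{equation}
The energies of \eqref{wm} and \eqref{free} are
$$E_{\mathrm{WM}}(f,g)=\pi\int_{0}^{\infty}\Big(g^{2}+(\partial_{r}f)^{2}+\frac{\sin^{2}f}{r^{2}}\Big)r\,dr,\qquad
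E(f,g)=\pi\int_{0}^{\infty}\Big(g^{2}+(\partial_{r}f)^{2}+\frac{f^{2}}{r^{2}}\Big)r\,dr.$$

C\^ote, Kenig, Lawrie and Schlag \cite{ckls} showed that a global solution of degree one, with less than three times the soliton energy, is asymptotically the sum of a free wave and a soliton $\Ql$ with $\lambda(t)=o(t)$. The first examples with $\lambda(t)\to0$ are due to Pillai \cite{p1}. For $b>0$, let $\Lambda_{b}$ consist of those $\lambda\in C^{\infty}([100,\infty))$ which obey, with some positive constants,
$$\frac{c}{\log^{b}(t)}\le\lambda(t)\le\frac{C}{\log^{b}(t)},\qquad|\lambda^{(k)}(t)|\le\frac{C_{k}}{t^{k}\log^{b+1}(t)}\quad(k\ge1).$$
We give a short proof of the main theorem of \cite{p1}, in the following form.

\begin{theorem}\label{mainthm}
Let $b>0$, $\lambda\in\Lambda_{b}$ and $T_{0}>100$. Then \eqref{wm} has a real-valued finite energy solution on $t\ge T_{0}$,
\begin{equation}\label{decomp}
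u(t,r)=\Ql(r)+v_{2}(t,r)+v_{e}(t,r),\qquad E_{\mathrm{WM}}(u,\partial_{t}u)<\infty,
\end{equation}
such that
\begin{equation}\label{v2props}
\Box_{1}v_{2}=0,\qquad E(v_{2},\partial_{t}v_{2})<\infty,\qquad v_{2}\in C^{\infty}([T_{0},\infty)\times[0,\infty)),
\end{equation}
and
\begin{equation}\label{lograte}
E\big(v_{e},\partial_{t}(\Ql+v_{e})\big)\le\frac{C}{t^{2}\log^{2b}(t)},\qquad t\ge T_{0}.
\end{equation}
\end{theorem}

A much larger class of length scales takes no extra work.

\begin{theorem}\label{genthm}
Let $0<\mu<1$ and $T_{0}>100$. Suppose that $\lambda\in C^{\infty}([100,\infty))$ satisfies
\begin{equation}\label{hyp}
0<\lambda(t)\le Ct^{\mu},\qquad|\lambda^{(k)}(t)|\le C_{k}\frac{\lambda(t)}{t^{k}}\quad(k\ge1).
\end{equation}
Then \eqref{wm} has a real-valued finite energy solution on $t\ge T_{0}$ which satisfies \eqref{decomp}, \eqref{v2props} and
\begin{equation}\label{genrate}
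E\big(v_{e},\partial_{t}(\Ql+v_{e})\big)^{1/2}\le Ct^{-\frac32(1-\mu)}+C\int_{t}^{\infty}\Big(\frac{\lambda(s)}{s^{2}}+|\lambda''(s)|\sqrt{\log s}\Big)ds,\qquad t\ge T_{0}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{mainthm}, given Theorem \ref{genthm}]
Every $\lambda\in\Lambda_{b}$ satisfies \eqref{hyp} with $\mu=\frac14$. The integrand in \eqref{genrate} is at most $Cs^{-2}\log^{-b}(s)$. So the right-hand side is at most $Ct^{-9/8}+Ct^{-1}\log^{-b}(t)$, which gives \eqref{lograte}.
\end{proof}

\noindent\emph{Remark} 1. In \cite[Theorems 1.1 and 1.2]{p1}, $T_{0}$ is large and the length scale is a $C^{4}$ function $\lambda+e$, with upper bounds on $e$ and its first four derivatives. Theorem \ref{mainthm} gives those statements with $e=0$.

\medskip
\noindent\emph{Remark} 2. In a second paper \cite{p2}, Pillai prescribed the length scale exactly, for $\lambda$ obeying the derivative bounds in \eqref{hyp} with $C_{1},C_{2}$ sufficiently small for large $t$. This covers $\lambda(t)=t^{a}$ for small $|a|$. Theorem \ref{genthm} with $\mu=\frac14$ implies \cite[Theorem 1.1]{p2}. With general $\mu$ it allows every $a<1$, which is the whole range of powers compatible with $\lambda(t)=o(t)$. We are not aware of an earlier construction in this range.

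\medskip
\noindent\emph{Remark} 3. The proofs in \cite{p1,p2} give an explicit formula for the radiation, or for its leading part. Here $v_{2}$ is obtained as a scattering state, and we do not compute its asymptotics.

\medskip
We now describe related work. The closest results are \cite{p1,p2}. The proof in \cite{p1} adds five corrections to the soliton and solves a Volterra equation for the length scale. The proof in \cite{p2} uses matched asymptotic expansions instead. Both pass from the approximate solution to an exact one through the distorted Fourier transform and the transference identity of Krieger, Schlag and Tataru \cite{kst}. We use none of these steps. Apart from calculus, we need only the contraction principle, the energy identity and uniqueness for the free wave equation, and interior regularity for the Laplacian.

Finite time blow-up for equivariant wave maps was established in \cite{kst,rs,rr}, and its relation to the radiation is studied in \cite{jlr,jyz}. Soliton resolution without the energy restriction of \cite{ckls} is proved in \cite{dkmm,jl}. Infinite time bubble towers in equivariance classes $k\ge3$ are constructed in \cite{hk}. For the quintic wave equation on $\R^{3+1}$, global solutions whose length scale is a small power of $t$ were found in \cite{dk}.

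Several ingredients of our argument are classical or borrowed. Exchanging space and time in a one-dimensional wave equation is a standard device in control theory \cite{z,sz}. The elliptic corrections in \cite{kst} are also integrated outward from zero data at $r=0$. Our comparison function is Poisson's integral for the Euler--Poisson--Darboux equation \cite{w}, and pointwise iteration against a positive wave kernel goes back to John \cite{john}. Taking the radiation odd in $t$ follows \cite{p1}. Cutting off the slowly decaying tail of the soliton is also standard; compare \cite{rr,jlr}. The contribution of this paper is to pose the whole nonlinear problem with data on the axis, and to observe that it is then a contraction.

\section{Notation}
We write $\|f\|$ for the norm of $L^{2}((0,\infty),r\,dr)$, and $\|f\|_{\He}^{2}=\|\partial_{r}f\|^{2}+\|f/r\|^{2}$. Integrating $\partial_{r}(f^{2})$ gives $\|f\|_{\infty}\le\|f\|_{\He}$. To $f(t,r)$ we associate the function $\widetilde f=e^{i\theta}f$ on $\R^{2+1}$. Then
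$$(\Delta-\partial_{tt})\widetilde f=e^{i\theta}\Box_{1}f\quad(r>0),\qquad\|\nabla_{x}\widetilde f\|_{L^{2}(\R^{2})}^{2}=2\pi\|f\|_{\He}^{2}.$$

From now on $\lambda$, $\mu$ and $T_{0}$ are as in Theorem \ref{genthm}. Constants $C$ may depend on these, on fixed cutoff functions, and on the number of derivatives taken. They never depend on $t$, $r$, or the index $n$ of an iteration. Since $|(\log\lambda)'|\le C_{1}/t$, we have for $s,t\ge100$
\begin{equation}\label{doubling}
\lambda(t)\ge C^{-1}t^{-C_{1}},\qquad C^{-1}\lambda(t)\le\lambda(s)\le C\lambda(t)\quad\text{if }t/2\le s\le2t.
\end{equation}
Finally, on the half-plane $\Omega=\{(t,r):t\in\R,\ r\ge0\}$ we set
$$\gamma=2-\frac\mu2\in\Big(\frac32,2\Big),\qquad\omega(t,r)=(1+|t|+r)^{-\gamma},\qquad\|g\|_{*}=\sup_{\Omega}\frac{|g|}{\omega}.$$
Note that $r^{3/2}\omega\le1$.

\section{Overview of the proof}
\noindent\textbf{Part 1: Solving outward from the axis.} Our ansatz $U$ is the soliton $\Ql$, cut off at $r\sim t$. We look for a solution $u=U+r^{3/2}z$ with $z$ bounded. This forces $\partial_{r}u(t,0)=2/\lambda(t)$, so there is no equation to solve for $\lambda$. The equation for $z$ is
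$$(\partial_{rr}-\partial_{tt})(r^{2}z)=H(t,r,z),\qquad\partial_{z}H=\cos(2u)-\tfrac14\quad(t\ge T_{0}).$$
We regard $r$ as the evolution variable. By d'Alembert's formula, $z(t,r)$ is one half of the mean value of $H$ over the triangle with vertices $(t\pm r,0)$ and $(t,r)$. Since $|\partial_{z}H|\le\frac54$, this fixed point problem is a contraction with constant $\frac58$. We extend the problem to $t<0$ so that $z$ is odd in $t$. The decay of $z$ then follows by comparison with an explicit eigenfunction of the averaging operator. Oddness supplies the decay for $r\gg t$ which makes the energy finite.

\medskip
\noindent\textbf{Part 2: Extracting the radiation.} With $v=r^{3/2}z$ known, we treat $t$ as time again. The pointwise bounds show that $\Box_{1}v\in L^{1}_{t}L^{2}(r\,dr)$, so $v$ scatters to a free wave $v_{2}$. These bounds are far from sharp when $r\sim t$. However, $v$ enters $\Box_{1}v$ only through a cubic term and a potential concentrated at $r\sim\lambda(t)$, and for those terms they give \eqref{genrate}.

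\section{Construction of the ansatz}
Fix $\chi\in C^{\infty}([0,\infty))$ with $0\le\chi\le1$, $\chi=1$ on $[0,\frac14]$, and $\chi=0$ on $[\frac12,\infty)$. For $t\ge100$, define
$$q=\pi-\Ql=2\arctan\frac{\lambda(t)}{r},\qquad U=\pi-\chi\Big(\frac rt\Big)q,\qquad
F=\partial_{tt}U-\partial_{rr}U-\frac1r\partial_{r}U+\frac{\sin(2U)}{2r^{2}}.$$
Both $\sin U$ and the error term $F$ vanish for $r\ge t/2$. We measure them against
$$\varphi=\sin q=\frac{2r\lambda(t)}{r^{2}+\lambda(t)^{2}}.$$
By the substitution $r=\lambda R$ and the first bound in \eqref{doubling},
\begin{equation}\label{phi}
\sqrt r\,\varphi\le2\sqrt\lambda,\qquad\|r^{-1/2}\varphi^{2}\|\le C\sqrt\lambda,\qquad\|\mathbf 1_{\{r\le t\}}\varphi\|\le C\lambda\sqrt{\log t}.
\end{equation}

\begin{lemma}\label{ansatz}
For $t\ge100$ and $k\ge0$,
\begin{equation}\label{Upoint}
|\partial_{t}^{k}U|\le C,\qquad|\partial_{t}^{k}\sin U|\le C\varphi,\qquad|\partial_{t}^{k}F|\le Ct^{-2}\varphi\,\mathbf 1_{\{r\le t/2\}}.
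\end{equation}
Moreover,
\begin{equation}\label{UL2}
\|F(t)\|\le C\Big(\frac{\lambda}{t^{2}}+|\lambda''|\sqrt{\log t}\Big),\qquad
E\big(U-\Ql,\partial_{t}U\big)^{1/2}\le C\Big(\frac\lambda t+|\lambda'|\sqrt{\log t}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have $r\partial_{r}q=-\sin q$ and $t\partial_{t}q=\frac{t\lambda'}{\lambda}\sin q$. By \eqref{hyp}, each $(t\partial_{t})^{j}\frac{t\lambda'}{\lambda}$ is bounded. Induction therefore gives
\begin{equation}\label{qsymb}
|\partial_{t}^{j}\partial_{r}^{l}q|\le Ct^{-j}r^{-l}\varphi,\qquad j+l\ge1.
\end{equation}
If $r\ge t/4$, then $\lambda\le Cr$, so $q\le2\lambda/r\le C\varphi$ and \eqref{qsymb} holds for $j=l=0$ as well.

In the region $r\le t/4$ we have $U=\Ql$, $\sin U=\varphi$ and $F=-\partial_{tt}q$, so \eqref{Upoint} follows from \eqref{qsymb}. Explicitly,
$$\partial_{t}U=-\frac{\lambda'}{\lambda}\varphi,\qquad F=-\frac{\lambda''}{\lambda}\varphi+\frac{4r\lambda(\lambda')^{2}}{(r^{2}+\lambda^{2})^{2}}.$$
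The last term has norm $C(\lambda')^{2}/\lambda\le C\lambda/t^{2}$. With \eqref{phi}, this bounds the contribution of the region to \eqref{UL2}.

In the region $t/4\le r\le t/2$, each derivative of $\pi-U$ of order $m\ge0$ is at most $Ct^{-m}\varphi$. This gives \eqref{Upoint}. Since $\varphi\le C\lambda/t$ here, the region contributes at most $C\lambda/t^{2}$ to $\|F\|$ and $C\lambda/t$ to $\|\partial_{t}U\|$.

Finally, $f=U-\Ql=(1-\chi(r/t))q$ is supported in $r\ge t/4$, and $|\partial_{r}f|+|f|/r\le C\lambda/r^{2}$. Hence $\|f\|_{\He}\le C\lambda/t$.
\end{proof}

\section{Solving the final equation}
\subsection{The equation for $z$}
Fix a smooth nondecreasing function $\zeta:\R\to[0,1]$, supported in $(100,\infty)$ and equal to $1$ on $[T_{0},\infty)$. Any product containing $\zeta(t)$ is understood to be zero for $0\le t\le100$. Let
\begin{equation}\label{Gdef}
G(t,r,v)=\zeta(t)\Big(F-\frac{2}{r^{2}}\int_{0}^{v}\sin^{2}(U+\sigma)\,d\sigma\Big),\qquad t\ge0,
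\end{equation}
and extend $G$ to negative times by $G(-t,r,-v)=-G(t,r,v)$. Since
$$\tfrac12\sin(2U+2v)-\tfrac12\sin(2U)-v=-2\int_{0}^{v}\sin^{2}(U+\sigma)\,d\sigma,$$
the function $u=U+v$ solves \eqref{wm} for $t\ge T_{0}$ provided that
\begin{equation}\label{veq}
\Box_{1}v=G(t,r,v).
\end{equation}
We will solve \eqref{veq} for all $t\in\R$. Put $v=r^{3/2}z$. The identity
$$\sqrt r\,\Box_{1}v=\Big(\partial_{rr}-\partial_{tt}-\frac{3}{4r^{2}}\Big)(\sqrt r\,v)$$
turns \eqref{veq} into
\begin{equation}\label{zeq}
(\partial_{rr}-\partial_{tt})(r^{2}z)=H(t,r,z):=\tfrac34z+\sqrt r\,G(t,r,r^{3/2}z).
\end{equation}
We have $H(-t,r,-z)=-H(t,r,z)$, and for $t\ge0$,
\begin{equation}\label{Hdef}
H(t,r,z)=\zeta\sqrt r\,F+z\Big(\frac34-2\zeta\int_{0}^{1}\sin^{2}(U+\sigma r^{3/2}z)\,d\sigma\Big).
\end{equation}
Thus $H$ and all its derivatives in $(t,z)$ are continuous on $\Omega\times\R$. From \eqref{Gdef}, $\partial_{z}H=\frac34-2\zeta\sin^{2}(U+r^{3/2}z)$ for $t\ge0$. Therefore
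\begin{equation}\label{lip}
|\partial_{z}H|\le\tfrac54\qquad\text{on }\Omega\times\R.
\end{equation}
For a function $z$ on $\Omega$, we write $H[z](t,r)=H(t,r,z(t,r))$.

\subsection{Estimates on the solution operator}
For $g\in C(\Omega)$, define $\K g\in C(\Omega)$ by
\begin{equation}\label{Kdef}
\K g(t,r)=\frac{1}{2r^{2}}\int_{0}^{r}\int_{t-r+\rho}^{t+r-\rho}g(s,\rho)\,ds\,d\rho
=\frac12\int_{0}^{1}\int_{\rho-1}^{1-\rho}g(t+r\sigma,r\rho)\,d\sigma\,d\rho.
\end{equation}
This is one half of the mean value of $g$ over a triangle, so
\begin{equation}\label{half}
\|\K g\|_{\infty}\le\tfrac12\|g\|_{\infty}.
\end{equation}
If $\partial_{t}g$ is also continuous, then $\partial_{t}\K g=\K\partial_{t}g$. In that case d'Alembert's formula says that $y=r^{2}\K g$ is the unique $C^{2}$ solution of $(\partial_{rr}-\partial_{tt})y=g$ with $y=\partial_{r}y=0$ at $r=0$, and
\begin{equation}\label{char}
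(\partial_{r}\pm\partial_{t})(r^{2}\K g)(t,r)=\int_{0}^{r}g(t\pm(r-\rho),\rho)\,d\rho.
\end{equation}
If $g$ is odd in $t$, then so is $\K g$, and for $t\ge0$ the $s$ integral in \eqref{Kdef} may be taken over $[\,|t-r+\rho|,\ t+r-\rho\,]$. Hence, for $g_{1},g_{2}$ odd in $t$,
\begin{equation}\label{compare}
|g_{1}|\le g_{2}\ \text{ on }\{t\ge0\}\quad\Longrightarrow\quad|\K g_{1}|\le\K g_{2}\ \text{ on }\{t\ge0\}.
\end{equation}

Let $h$ be the smooth odd function on $\R$ which equals $\zeta(t)\sqrt{\lambda(t)}/t^{2}$ for $t>0$. Our comparison function is
$$M(t,r)=\int_{-1}^{1}h(t+r\sigma)(1-\sigma^{2})\,d\sigma.$$

\begin{lemma}\label{Mlemma}
The function $M$ is odd in $t$, and $\K M=\frac12M$. There is a constant $B>0$ such that
\begin{equation}\label{Mbounds}
|H[0]|\le BM\le C\omega\qquad\text{for }t\ge0.
\end{equation}
In addition, $M(t,r)\le C\sqrt{\lambda(t)}/t^{2}$ for $t\ge100$ and $r\le t/2$.
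\end{lemma}

\begin{proof}
Oddness is clear. One integration by parts gives
$$(\partial_{tt}-\partial_{rr})M=\int_{-1}^{1}h''(t+r\sigma)(1-\sigma^{2})^{2}\,d\sigma=\frac4r\int_{-1}^{1}h'(t+r\sigma)\,\sigma(1-\sigma^{2})\,d\sigma=\frac4r\partial_{r}M.$$
So $(\partial_{rr}-\partial_{tt})(r^{2}M)=2M$. Since $r^{2}M$ has zero Cauchy data at $r=0$, we get $M=2\K M$.

Let $t\ge0$ and $r>0$. Since $h$ is odd,
\begin{equation}\label{Mfold}
M(t,r)=\frac{1}{r^{3}}\int_{0}^{t+r}h(s)\Big[\big(r^{2}-(t-s)^{2}\big)_{+}-\big(r^{2}-(t+s)^{2}\big)_{+}\Big]ds.
\end{equation}
The bracket lies between $0$ and $4ts$, and $0\le h(s)\le C(1+s)^{-\gamma}$ for $s\ge0$. Hence $M\ge0$. If $r\le\max\{1,t/2\}$, the bound $M\le C\omega$ is immediate from the definition of $M$. Otherwise, \eqref{Mfold} and $\gamma<2$ give
$$M\le\frac{Ct}{r^{3}}\int_{0}^{3r}s^{1-\gamma}\,ds\le Cr^{-\gamma}\le C\omega.$$

Now let $t\ge100$ and $r\le t/2$. By \eqref{doubling}, $0\le h(t+r\sigma)\le C\sqrt{\lambda(t)}/t^{2}$ for $|\sigma|\le1$, which proves the last assertion. Since $\zeta$ is nondecreasing, \eqref{doubling} also gives $h(t)\le Ch(t+r\sigma)$ for $0\le\sigma\le1$. Thus, by \eqref{Upoint} and \eqref{phi},
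$$|H[0]|=\zeta\sqrt r\,|F|\le Ch(t)\le CM.$$
In the rest of $\{t\ge0\}$, $H[0]$ vanishes.
\end{proof}

The next lemma serves only to prove regularity.

\begin{lemma}\label{dtlemma}
If $g,\partial_{t}g\in C(\Omega)$, then $\|\partial_{t}\K g\|_{*}\le\frac58\|\partial_{t}g\|_{*}+C\|g\|_{*}$.
\end{lemma}

\begin{proof}
Let $d=1+|t|+r$. Suppose first that $r\le d/20$. On the triangle in \eqref{Kdef} we have $1+|s|+\rho\ge d-2r\ge\frac{9}{10}d$, so $\omega(s,\rho)\le(\frac{10}{9})^{2}\omega(t,r)\le\frac54\omega(t,r)$. Hence $|\K\partial_{t}g|\le\frac58\|\partial_{t}g\|_{*}\,\omega$ at $(t,r)$. If instead $r\ge d/20$, then \eqref{char} gives
\[
|\partial_{t}\K g(t,r)|\le\frac{\|g\|_{*}}{r^{2}}\int_{0}^{\infty}\frac{d\rho}{(1+\rho)^{\gamma}}\le\frac{C\|g\|_{*}}{d^{2}}\le C\|g\|_{*}\,\omega(t,r).\qedhere
\]
\end{proof}

\subsection{The iteration}
\begin{proposition}\label{zprop}
There exists $z\in C(\Omega)$, odd in $t$, such that $z=\K H[z]$ and $|z|\le CM$ for $t\ge0$. All $t$ derivatives of $z$ exist and are continuous on $\Omega$, and
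\begin{equation}\label{zder}
|\partial_{t}^{k}z|+|\partial_{t}^{k}H[z]|\le C\omega,\qquad k\ge0.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{lip}, \eqref{half} and \eqref{Mbounds}, the map $z\mapsto\K H[z]$ is a contraction with constant $\frac58$ on the bounded continuous functions on $\Omega$ which are odd in $t$. So the iterates $z_{0}=0$, $z_{n+1}=\K H[z_{n}]$ converge uniformly to a fixed point $z$.

Suppose that $|z_{n}|\le\frac43BM$ for $t\ge0$. Then, for $t\ge0$,
$$|H[z_{n}]|\le|H[0]|+\tfrac54|z_{n}|\le\tfrac83BM,$$
so \eqref{compare} and $\K M=\frac12M$ give $|z_{n+1}|\le\frac43BM$. This bound therefore holds for every $z_{n}$, and for $z$.

Each $z_{n}$ has continuous $t$ derivatives of all orders. We claim that $\sup_{n}\|\partial_{t}^{k}z_{n}\|_{*}<\infty$ for every $k$. For $k=0$ this follows from \eqref{Mbounds}. Let $k\ge1$, and assume the claim for all $j<k$. Since $r^{3/2}\omega\le1$, the functions $\partial_{t}^{j}(r^{3/2}z_{n})$ with $j<k$ are bounded uniformly in $n$. By \eqref{Upoint} and \eqref{phi}, all $t$ derivatives of $U$ are bounded, and all $t$ derivatives of $\zeta\sqrt rF$ are $O(\omega)$.

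Now differentiate \eqref{Hdef}, with $z=z_{n}$, at most $k$ times in $t$. Apart from $(\partial_{z}H)\,\partial_{t}^{k}z_{n}$, each term is either a derivative of $\zeta\sqrt rF$, or some $\partial_{t}^{j}z_{n}$ with $j<k$ times a uniformly bounded function. With \eqref{lip}, this gives
\begin{equation}\label{Hder}
\|\partial_{t}^{k-1}H[z_{n}]\|_{*}\le C,\qquad\|\partial_{t}^{k}H[z_{n}]\|_{*}\le\tfrac54\|\partial_{t}^{k}z_{n}\|_{*}+C.
\end{equation}
Lemma \ref{dtlemma}, applied to $g=\partial_{t}^{k-1}H[z_{n}]$, yields
$$\|\partial_{t}^{k}z_{n+1}\|_{*}\le\tfrac{25}{32}\|\partial_{t}^{k}z_{n}\|_{*}+C.$$
As $z_{0}=0$, the claim follows.

Finally, Taylor's formula gives $\|\partial_{t}g\|_{\infty}^{2}\le4\|g\|_{\infty}\|\partial_{t}^{2}g\|_{\infty}$. Applying this to $g=\partial_{t}^{j}(z_{n}-z_{m})$ for $j=0,1,\dots$ in turn, we see that every $\partial_{t}^{k}z_{n}$ converges uniformly. The claim and \eqref{Hder} then give \eqref{zder} in the limit.
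\end{proof}

From now on, $v=r^{3/2}z$. By Proposition \ref{zprop}, $r^{2}z$ is a $C^{2}$ solution of \eqref{zeq}, so $v$ is a $C^{2}$ solution of \eqref{veq} in $r>0$. The proposition, Lemma \ref{Mlemma} and \eqref{char} give
\begin{align}
&|\partial_{t}^{k}v|\le Cr^{3/2}\omega,\qquad|\partial_{r}v|\le Cr^{1/2}&&\text{on }\Omega,\label{vglobal}\\
&|v|\le Cr^{3/2}\sqrt{\lambda(t)}/t^{2}&&\text{for }t\ge100,\ r\le t/2.\label{vinner}
\end{align}
Also, $v$ has finite energy at $t=0$. Indeed $v(0,r)=0$ by oddness. On the two characteristics in \eqref{char} which end at $(0,r)$, the weight $\omega$ equals $(1+r)^{-\gamma}$. Hence
\begin{equation}\label{data}
\|\partial_{t}v(0)\|^{2}=\int_{0}^{\infty}|\partial_{t}(r^{2}z)(0,r)|^{2}\,dr\le C\int_{0}^{\infty}\frac{r^{2}\,dr}{(1+r)^{2\gamma}}<\infty,
\end{equation}
because $\gamma>\frac32$.

\section{The energy of the solution, and its decomposition}
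We abbreviate $G(t,r,v(t,r))$ to $G$. This function is odd in $t$ and vanishes for $|t|\le100$.

\begin{lemma}\label{Glemma}
For $t\ge100$,
\begin{equation}\label{GL2}
\|G(t)\|\le C\Big(\frac{\lambda(t)}{t^{2}}+|\lambda''(t)|\sqrt{\log t}+t^{-1-\frac32(1-\mu)}\Big).
\end{equation}
For every $k\ge0$, the function $t\mapsto\|\partial_{t}^{k}G(t)\|$ is bounded and integrable on $\R$.
\end{lemma}

\begin{proof}
For $t\ge100$, write \eqref{Gdef} as
$$G=\zeta F-\frac{2\zeta v}{r^{2}}\int_{0}^{1}\sin^{2}(U+\sigma v)\,d\sigma.$$
We have $|\sin(U+\sigma v)|\le C\varphi\mathbf 1_{\{r\le t/2\}}+|v|$. So \eqref{vinner} and \eqref{vglobal} give
$$|G|\le|F|+C\frac{\sqrt\lambda}{t^{2}}\,r^{-1/2}\varphi^{2}+Cr^{5/2}\omega^{3}.$$
By scaling, $\|r^{5/2}\omega^{3}\|\le Ct^{\frac72-3\gamma}=Ct^{-1-\frac32(1-\mu)}$. Together with \eqref{phi} and \eqref{UL2}, this proves \eqref{GL2}.

Next, the addition formula for the sine, \eqref{Upoint} and \eqref{vglobal} give $|\partial_{t}^{j}\sin(U+\sigma v)|\le C(\varphi+r^{3/2}\omega)$ for all $j\ge0$. Therefore
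$$|\partial_{t}^{k}G|\le C\big(t^{-2}\varphi\mathbf 1_{\{r\le t/2\}}+t^{-\gamma}r^{-1/2}\varphi^{2}+r^{5/2}\omega^{3}\big).$$
By \eqref{phi} and \eqref{hyp}, $\|\partial_{t}^{k}G(t)\|\le Ct^{\mu-2}\sqrt{\log t}+Ct^{-1-\frac32(1-\mu)}$. This is integrable on $[100,\infty)$ because $\mu<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
\textbf{Step 1: The free wave.} For real $g\in L^{2}(r\,dr)$, the solution of the free wave equation on $\R^{2+1}$ with data $(0,\widetilde g)$ has the form $e^{i\theta}S(t)g$, with $S(t)g$ real and radial. This follows from rotation and reflection symmetry. The energy identity reads $E(S(t)g,\partial_{t}S(t)g)=\pi\|g\|^{2}$. Define
$$v_{1}(t)=\int_{t}^{\infty}S(t-s)G(s)\,ds=\int_{0}^{\infty}S(-s)G(t+s)\,ds,\qquad v_{2}=v-v_{1}.$$
By Lemma \ref{Glemma} and the first formula, $(v_{1},\partial_{t}v_{1})\in C(\R;\He\times L^{2})$, the equation $(\Delta-\partial_{tt})\widetilde v_{1}=\widetilde G$ holds in distributions on $\R^{2+1}$, and
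\begin{equation}\label{v1energy}
E(v_{1},\partial_{t}v_{1})^{1/2}(t)\le\sqrt\pi\int_{t}^{\infty}\|G(s)\|\,ds.
\end{equation}
By Lemma \ref{Glemma} and the second formula, every $\partial_{t}^{k}v_{1}$ is bounded in $\He$, and hence in $L^{\infty}$.

The equation $(\Delta-\partial_{tt})\widetilde v=\widetilde G$ also holds in distributions on all of $\R^{2+1}$. To see this, apply Green's formula on $\{r>\varepsilon\}$; the boundary terms tend to zero with $\varepsilon$ by \eqref{vglobal}. Thus $(\Delta-\partial_{tt})\widetilde v_{2}=0$, and so
$$(\Delta+\partial_{tt})^{k}\widetilde v_{2}=2^{k}\partial_{t}^{2k}\widetilde v_{2}\in L^{\infty}(\R^{2+1})\qquad\text{for every }k.$$
Interior elliptic regularity gives $\widetilde v_{2}\in H^{2k}_{\mathrm{loc}}$ for every $k$. Hence $\widetilde v_{2}$ is smooth, and restricting to $\theta=0$ gives $v_{2}\in C^{\infty}(\Omega)$.

By \eqref{data} and \eqref{v1energy}, the data of $v_{2}$ at $t=0$ lie in $\He\times L^{2}$. Uniqueness for the free wave equation and the energy identity now give $(v_{2},\partial_{t}v_{2})\in C(\R;\He\times L^{2})$, with constant finite energy. This proves \eqref{v2props}.

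\medskip
\noindent\textbf{Step 2: The error.} For $t\ge T_{0}$, put
$$u=U+v,\qquad v_{e}=\big(U-\Ql\big)+v_{1}.$$
Then $u=\Ql+v_{2}+v_{e}$ and $\Ql+v_{e}=U+v_{1}$. By \eqref{UL2} and \eqref{v1energy},
$$E\big(v_{e},\partial_{t}(\Ql+v_{e})\big)^{1/2}\le C\Big(\frac{\lambda(t)}{t}+|\lambda'(t)|\sqrt{\log t}+\int_{t}^{\infty}\|G(s)\|\,ds\Big).$$
By \eqref{doubling}, $\lambda(t)/t\le C\int_{t}^{2t}\lambda(s)s^{-2}\,ds$. By \eqref{hyp}, $\lambda'(t)\to0$, so $|\lambda'(t)|\le\int_{t}^{\infty}|\lambda''(s)|\,ds$. Now \eqref{genrate} follows from \eqref{GL2}.

\medskip
\noindent\textbf{Step 3: Finite energy.} The function $u$ is real and solves \eqref{wm} classically for $t\ge T_{0}$, $r>0$. By \eqref{vglobal}, we have $u(t,0)=0$, $\partial_{r}u(t,0)=2/\lambda(t)$ and $u(t,\infty)=\pi$, and $\Phi_{u}$ is $C^{1}$ across the axis. As in Step 1, the equation therefore holds in distributions across the axis too.

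From the formula for $U$ and Step 1, $u-Q_{1}\in C^{0}_{t}\He\subset C^{0}_{t}L^{\infty}$ and $\partial_{t}u\in C^{0}_{t}L^{2}$. Since the sine is Lipschitz, the three functions $\partial_{t}u$, $\partial_{r}u$ and $r^{-1}\sin u$ belong to $C^{0}_{t}L^{2}(r\,dr)$. In particular $E_{\mathrm{WM}}(u,\partial_{t}u)<\infty$. The derivatives $\partial_{t}\Phi_{u}$, $\partial_{r}\Phi_{u}$ and $r^{-1}\partial_{\theta}\Phi_{u}$ are these three functions multiplied by unit vectors which belong to $C^{0}_{t}L^{\infty}$. Hence $\Phi_{u}\in C^{0}_{t}\dot H^{1}$ and $\partial_{t}\Phi_{u}\in C^{0}_{t}L^{2}$, so $u$ is a finite energy solution.
\end{proof}

\end{document}
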